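# Shannon–McMillan theorems along arbitrary sets and exact surface-order large deviations for attractive Gibbs measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Shannon–McMillan theorem that is uniform over all finite subsets of $\mathbb Z^d$. It holds for random fields with the strong 0–1 law and for factors of i.i.d. fields. It contains Brettschneider's theorem along planar curves, and it fails for some tail-trivial fields. We then determine the exact surface-order rate at which the empirical field of an attractive Gibbs measure approaches a mixture of the minimal and the maximal phase. The rate is given by the Wulff variational problem, in every dimension $d\ge2$, at every temperature, and without any symmetry of the interaction.

## 1. Introduction

When Gibbs measures coexist, the volume-order rate function of the empirical field vanishes on all stationary ones, and the relevant probabilities have to be measured on the scale of a surface. Föllmer and Ort [FO] introduced entropies along the faces of boxes for this purpose. Brettschneider [Br] carried their program over to planar curves and obtained two theorems: a Shannon–McMillan theorem along the blowups of a curve, and a lower bound for large deviations. We strengthen both.

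**Shannon–McMillan theorems.** The theorem in [Br] assumes $d=2$, the strong 0–1 law, and a uniform lower bound on the conditional probabilities. Theorem 3.1 needs no such lower bound, holds in every dimension, and applies to *all* large finite sets. It also covers all factors of i.i.d. fields. The representation of the limit as a mixture of entropies along tangents extends to Lipschitz hypersurfaces (Corollary 3.2). One might hope to get by with the ordinary 0–1 law. Example 3.3 shows that this is impossible, even for squares.

**Large deviations in the phase transition regime.** Let $P^-\ne P^+$ be the minimal and maximal Gibbs measures of an attractive interaction, and let $P^\alpha=\alpha P^-+(1-\alpha)P^+$. The bounds in [FO] and [Br] estimate from below the $P^+$-probability that the empirical field $R_n$ is close to $P^\alpha$. We identify the limit itself (Theorem 5.1). If the surface tension $\tau$ is nondegenerate, then
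$$
\lim_{A\downarrow P^\alpha}\ \lim_{n\to\infty}\frac1{n^{d-1}}\log P^+[R_n\in A]
=-\inf\Big\{\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}:\ E\subset[-1,1]^d,\ |E|=2^d\alpha\Big\},
$$
where the inner limit may be read as $\liminf$ or as $\limsup$. If $\tau$ is degenerate, the same holds with sets replaced by densities, so no positivity assumption is needed.

Exact rates of this kind are known for particular models:

- the planar Ising model [DKS], [I];
- the Ising model in higher dimensions [Bo1], [CP], [Bo2];
- finite-range Ising ferromagnets and Potts models, under coarse-graining hypotheses [BIV], [CP];
- a low-temperature model without spin-flip symmetry [BP].

These proofs use planar duality, low-temperature expansions, or Pisztora's coarse graining [P] of the random-cluster representation. Recently [GKPPS] obtained surface-order bounds, with unmatched constants, for a large class of flip-symmetric models. Our argument uses only attractiveness and finite range.

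Two questions are left open. We do not decide whether coexistence forces $\tau$ to be nondegenerate. If there are stationary Gibbs measures other than the $P^\alpha$, we do not compute the rate at them.

**About the proofs.** We generate all configurations from one family of uniform variables by successive quantile transformations. This is the Knothe coupling, which [GRST] used to prove the four functions theorem. In this representation the free energy is a sum of local submodular terms, as at zero temperature. Duality then produces stationary flows, analogous to the calibrations of periodic surface energies in [CGN]. They give the sharp constant.

The main difficulty is to exclude fine mixtures of the two phases. Each flow yields an approximate conservation law for the local phase, valid on all Lipschitz surfaces at once. The div–curl lemma turns these laws into strong compactness, which takes the place of coarse graining.

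**Outline of the paper.** Section 2 fixes notation and Section 3 proves the Shannon–McMillan theorem. Section 4 constructs the surface tension. Section 5 proves the large deviation theorem and does not depend on Section 3.

## 2. Random fields

Let $\Upsilon$ be a finite set, $\Omega=\Upsilon^{\mathbb Z^d}$, $(\theta_v\omega)_w=\omega_{v+w}$ and $V_n=[-n,n]^d\cap\mathbb Z^d$. We write $\prec$ for the lexicographical order and $\mathcal F_J$ for the $\sigma$-algebra generated by $\omega_J$.

A stationary measure $P$ satisfies the *strong 0–1 law* [FO] if $\bigcap_k\mathcal F_{J\cup V_k^c}=\mathcal F_J$ mod $P$ for every $J\subset\mathbb Z^d$. It is a *factor of an i.i.d. field* if it is the image of such a field under a measurable shift-equivariant map. Either property implies mixing.

The information in a finite set $L$ is $\mathcal I_L=-\log P[\omega_L]$, and its mean is the entropy $H(\omega_L)$. For $S\subset\mathbb Z^d$ put $S^-=\{w\in S:w\prec0\}$ and
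$$h_k(S)=H(\omega_0\mid\omega_{S^-\cap V_k}),\qquad h(S)=H(\omega_0\mid\omega_{S^-})=\lim_k h_k(S).$$
Finite sets $L_n$ *converge locally* to a random set $\mathcal S$ if $L_n-v_n$ converges in law to $\mathcal S$ in $\{0,1\}^{\mathbb Z^d}$, where $v_n$ is uniform in $L_n$. The relative entropy of $\mu$ with respect to $P$ on $\mathcal F_\Lambda$ is denoted by $H_\Lambda(\mu|P)$.

## 3. A Shannon–McMillan theorem along general shapes

**Theorem 3.1.** *Let $P$ satisfy the strong 0–1 law or be a factor of an i.i.d. field. Then*
$$\lim_{k\to\infty}\ \limsup_{N\to\infty}\ \sup_{N\le|L|<\infty}\ \frac1{|L|}\Big\|\mathcal I_L-\sum_{v\in L}h_k(L-v)\Big\|_{L^1(P)}=0.$$
*In particular, if $|L_n|\to\infty$ and $L_n$ converges locally to $\mathcal S$, then $|L_n|^{-1}\mathcal I_{L_n}\to E\,h(\mathcal S)$ in $L^1(P)$.*

**Proof.** There are $R^d$ grid partitions of $\mathbb Z^d$ into cubes $Q$ of side $R$. Let $H^R(L)$ be the average over them of $\sum_QH(\omega_{L\cap Q})$. The chain rule gives
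$$H(\omega_L)\le\sum_{v\in L}h_R(L-v)\le H^R(L).\tag{3.1}$$
We claim that $\varepsilon_R:=\sup_L|L|^{-1}\big(H^R(L)-H(\omega_L)\big)$ tends to $0$.

Assume the strong 0–1 law, and put $h_k^*(S)=H(\omega_0\mid\omega_{S^-\cup V_k^c})$. The functions $h_k-h_k^*$ are continuous on the compact space $\{0,1\}^{\mathbb Z^d}$ and decrease to $0$. By Dini's theorem the convergence is uniform. The claim follows from
$$H(\omega_L)\ge\sum_{v\in L}h_k^*(L-v),\qquad H^R(L)\le\sum_{v\in L}h_k(L-v)+C|L|k/R .$$

Now let $\omega$ be a factor of an i.i.d. field. Approximate it by a factor $\omega'$ of finite range $k$. Given $\delta>0$, Fano's inequality lets us arrange that $|H(\omega_J)-H(\omega'_J)|\le\delta|J|$ for all finite $J$. For $\omega'$ the cubes become independent once boundary layers of width $k$ are removed. Thus $\varepsilon_R\le2\delta+Ck/R$, which proves the claim.

Choose a partition for which $Z=\sum_Q\mathcal I_{L\cap Q}-\mathcal I_L$ has mean at most $\varepsilon_R|L|$. Since $Ee^{-Z}\le1$, we have $E|Z|\le\varepsilon_R|L|+2$. The sum $\sum_Q\mathcal I_{L\cap Q}$ has at most $|L|$ nonzero terms, each a translate of one of finitely many bounded local functions. By mixing, its variance is $o(|L|^2)$ for fixed $R$. Together with (3.1) this proves the first assertion. The second follows because $h_k$ is continuous and decreases to $h$. ∎

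For a slope $\lambda\in\mathbb R^{d-1}$ define
$$S_{\lambda,t}=\{(z,\lfloor\lambda\cdot z+t\rfloor):z\in\mathbb Z^{d-1}\},\qquad h_\lambda=\int_0^1h(S_{\lambda,t})\,dt .$$
As in [Br], we approximate the blowups of a shape by polyhedral ones.

**Corollary 3.2.** *Let $P$ be as in Theorem 3.1 and let $\psi$ be Lipschitz on a box $O\subset\mathbb R^{d-1}$. Let $\psi_n$ be piecewise affine on $nO$, with $(\nabla\psi_n)(n\,\cdot)\to\nabla\psi$ in measure. Assume that, for each $R$, $\psi_n$ is affine on $z+[-R,R]^{d-1}$ for all but $o(n^{d-1})$ lattice points $z\in nO$. Then, with $L_n=\{(z,\lfloor\psi_n(z)\rfloor):z\in nO\cap\mathbb Z^{d-1}\}$,*
$$n^{1-d}\,\mathcal I_{L_n}\longrightarrow\int_Oh_{\nabla\psi(x)}\,dx\qquad\text{in }L^1(P).$$

**Proof.** Tile $nO$ by cubes whose side tends to infinity so slowly that $\psi_n$ is affine on all but a vanishing fraction of them. By Theorem 3.1 it suffices to show the following. If $\lambda_n\to\lambda$, the $a_n$ are arbitrary, and $z$ is uniform in a growing cube, then $S_{\lambda_n,\{\lambda_n\cdot z+a_n\}}$ converges in law to $S_{\lambda,t}$ with $t$ uniform.

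If $\lambda$ has an irrational component, then $\{\lambda_n\cdot z+a_n\}$ is asymptotically uniform by Weyl's criterion. Moreover $(\lambda,t)\mapsto S_{\lambda,t}$ is continuous at almost every $t$.

Otherwise let $m$ be the least common denominator of the components of $\lambda$. Then $S_{\lambda,t}$ depends only on $\lfloor mt\rfloor$, and
$$\lfloor m(\lambda_n\cdot z+a_n)\rfloor=m\lambda\cdot z+\lfloor m((\lambda_n-\lambda)\cdot z+a_n)\rfloor .$$
The last term is constant on all but a vanishing fraction of the windows of any fixed size, and $m\lambda\cdot z$ is equidistributed modulo $m$. ∎

Suppose finitely many such graphs, over any coordinate hyperplanes, come within bounded distance of each other at only $o(n^{d-1})$ sites. The local limit of their union is then the mixture of their local limits, so the integrals add. For $d=2$ this gives the theorem along curves of [Br], normalized per lattice site.

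**Example 3.3.** *There is a stationary tail-trivial field on $\mathbb Z^2$, with conditional probabilities bounded away from $0$, for which the limit formula of Theorem 3.1 fails along the boundaries of squares.*

The construction is a planar version of random walk in random scenery [K]. Select each lattice square $Q$ of side $2^k$, $k\ge6$, independently with probability $4^{-k}$, and put
$$\Phi(v)=v_1+\sum_{Q\text{ selected}}\big(1_Q(v)-1_Q(0)\big).$$
The mean number of selected squares separating two given neighbours is $1/16$, and $E|\Phi(v)-v_1|=O(\log(2+|v|))$. Let $(\sigma_j)_{j\in\mathbb Z}$ be independent of $\Phi$ and i.i.d. uniform on $N$ letters. Put $\omega_v=\sigma_{\Phi(v)}$, and then resample each $\omega_v$ uniformly with probability $1/16$, independently. The resulting field is stationary, and its conditional probabilities are at least $1/(16N)$.

On $n$ consecutive sites of a row, $\Phi$ takes on average at least $\frac{15}{16}n-1$ values. The formula would therefore assign to the boundary of $[0,n]^2$ an entropy of at least $(\frac{15}8-o(1))\,n\log N$. But on this boundary $\Phi$ takes on average at most $n+o(n)$ values, and $n/4$ sites are resampled. The function $\Phi$ and the set of resampled sites have entropy at most $Cn$ there, with $C$ independent of $N$. So the entropy is at most $(\frac54+o(1))\,n\log N+Cn$, and the formula fails for large $N$.

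To prove tail triviality, let $N_R$ count the selected squares inside $V_R$ that contain $0$. The sequence $\sigma'_j=\sigma_{j-N_R}$ is i.i.d. and independent of the squares. Let $\mathcal G_R$ be generated by $\sigma'$, the squares not contained in $V_R$, and the resampling outside $V_R$. Then $\mathcal G_R\supset\mathcal F_{V_R^c}$.

Let $A\in\mathcal F_{V_m}$. Choose $k$ so that, with probability at least $1-\varepsilon$, no selected square of side greater than $2^k$ separates two points of $V_m$. Let $N'_R$ be the contribution of these larger sizes to $N_R$. For large $R$, $P[A|\mathcal G_R]$ is within $\varepsilon$ in $L^1$ of $\sum_jP[N'_R=j]\,F(\sigma'_{j+\cdot})$, where $F$ is a local function not depending on $R$. The variance of this sum is at most $C_F\max_jP[N'_R=j]$. This tends to $0$, since $N'_R$ is a sum of independent Bernoulli variables with diverging variance. Hence $P[A|\mathcal F_{V_R^c}]\to P[A]$. ∎

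## 4. Gibbs measures and surface tension

From now on $d\ge2$ and $\Upsilon=\{0,\dots,q\}$. The constant configurations $0$ and $q$ are denoted by $-$ and $+$. The formal Hamiltonian is $\sum_v\phi(\omega_{v+B})$, where $B=V_r$, $r\ge1$, and $\phi:\Upsilon^B\to\mathbb R$ is *attractive*:
$$\phi(\eta\vee\zeta)+\phi(\eta\wedge\zeta)\le\phi(\eta)+\phi(\zeta).$$
This covers all attractive pair interactions of finite range with arbitrary one-site terms. In particular it covers the nearest-neighbour Markov setting of [FO] and [Br].

Let $\gamma_\Lambda^\pm$ and $Z_\Lambda^\pm$ be the Gibbs distributions and partition functions in $\Lambda$ with boundary condition $\pm$, formed with the energy $\sum_{v\in\Lambda+B}\phi(\omega_{v+B})$. We use the following standard facts [Pr], [G].

- Gibbs distributions increase stochastically with the boundary condition.
- The $\gamma^\pm_\Lambda$ converge to the maximal and minimal Gibbs measures $P^\pm$.
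- The pressure $\mathsf p(t)$ of $\phi-t\omega_0$ has one-sided derivatives $\mathsf p'(0\pm)=m^\pm:=\int\omega_0\,dP^\pm$.

We assume $P^-\ne P^+$, that is, $m^-<m^+$. Constants $C$ depend only on $d$ and $\phi$ unless otherwise indicated.

### 4.1 Adapted fields

Let $U=(U_v)_{v\in\mathbb Z^d}$ be i.i.d. uniform on $[0,1]$, with expectation $\mathbb E$. A *rule at $v$* is a $\Upsilon$-valued function $Y$ of $(U_w)_{w\preceq v}$ that is nondecreasing in $U_v$. Put $S_v(Y)=H(Y\mid U_w,\,w\prec v)$. A field $X$ is *adapted* if each $X_v$ is a rule at $v$. Its free energy at $v$ is
$$f_v(X)=\mathbb E\,\phi(X_{v+B})-S_v(X_v).$$
This quantity is bounded and depends only on $X_{v+B}$. By Fano's inequality it is uniformly continuous under convergence in probability.

Adaptedness is preserved by $\wedge$ and $\vee$, by the translations $X\mapsto(X_{v-z}\circ\theta_z)_v$, and by pasting fields together along deterministic sets. The *quantile field* of a measure $\mu$ on $\Upsilon^\Lambda$, $\Lambda$ finite, is defined in lexicographical order: $X_v$ is the $U_v$-quantile of the conditional law of $\omega_v$ given the earlier values.

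**Lemma 4.1.**

(a) *The functions $-S_v$ and $f_v$ are submodular.*

(b) *We have $\sum_{v\in\Lambda}S_v(X_v)\le H(X_\Lambda)$, with equality for quantile fields. Hence, if $X=+$ off $\Lambda$ and $X_\Lambda$ has law $\mu$, then*
$$\sum_{v\in\Lambda+B}f_v(X)\ge H_\Lambda(\mu|\gamma_\Lambda^+)-\log Z_\Lambda^+,$$
*with equality for the quantile field. The same holds for other boundary conditions.*

(c) *Let $X^{\Lambda,\pm}$ be the quantile field of $\gamma^\pm_\Lambda$, extended by $\pm$. As $\Lambda\uparrow\mathbb Z^d$, these fields converge monotonically to translation-invariant adapted fields $X^-\le X^+$ with laws $P^\pm$. Moreover $f_v(X^\pm)=-\mathsf p(0)$.*

**Proof.** (a) Given the past, a rule is described by its jump points $0=t_0\le t_1\le\dots\le t_{q+1}=1$ as a function of $U_v$. Then $-S_v=\mathbb E\sum_i(t_{i+1}-t_i)\log(t_{i+1}-t_i)$. A convex function of a difference is submodular, and $\vee,\wedge$ act on the jump points as $\wedge,\vee$.

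(b) This is the chain rule for entropy.

(c) Induction along $\prec$, using stochastic monotonicity, shows that $X^{\Lambda,+}$ decreases with $\Lambda$, that $X^{\Lambda,-}$ increases, and that $X^{\Lambda,-}\le X^{\Lambda,+}$. If $v+V_R\subset\Lambda$, then $X^+\le X^{\Lambda,+}\le X^{v+V_R,+}$. So $f_v(X^{\Lambda,+})$ is uniformly close to $f_0(X^+)$ for $v$ deep inside $\Lambda$. Now divide $\sum_{v\in\Lambda+B}f_v(X^{\Lambda,+})=-\log Z_\Lambda^+$ by $|\Lambda|$ and let $\Lambda$ run through cubes. The same argument applies to $X^-$. ∎

Define the excess free energy $e_v=f_v+\mathsf p(0)$. A *droplet* is an adapted field that equals $X^+$ off a finite set. Its energy is $\mathcal E(X)=\sum_ve_v(X)$.

**Lemma 4.2.** *Let $X$ be a droplet with law $\mu$. Then $0\le H_\Lambda(\mu|P^+)\le\mathcal E(X)$ for every finite $\Lambda$. The same holds with $+$ and $-$ exchanged.*

**Proof.** Let $J\supset\Lambda$ be finite with $X=X^+$ off $J$. Let $X'$ equal $X$ on $J$ and $X^{V_N,+}$ elsewhere. For large $N$, Lemma 4.1(b) gives
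$$H_\Lambda(\mu|\gamma^+_{V_N})\le\sum_{v\in J+B}\big(f_v(X')-f_v(X^{V_N,+})\big).$$
Let $N\to\infty$. ∎

A bar will denote the average over a block: $\bar a_v=|V_K|^{-1}\sum_{w\in v+V_K}a_w$. The next lemma says that a field of small excess free energy lies essentially between $X^-$ and $X^+$.

**Lemma 4.3.** *For $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $K$, all $v$ and all adapted $X$,*
$$\mathbb E\,\overline{(X-X^+)_+}_{\,v}+\mathbb E\,\overline{(X^--X)_+}_{\,v}\le\varepsilon+C_\varepsilon\,\bar e_v(X).$$

**Proof.** By Lemma 4.1(b) and the Gibbs inequality, for each $t$,
$$\bar e_v(X)-t\,\mathbb E\bar X_v\ge\mathsf p(0)-\mathsf p(t)-o(1)$$
as $K\to\infty$, uniformly in $X$. Taking $t=0$ and using submodularity, we get $\bar e_v(X\vee X^+)\le\bar e_v(X)+o(1)$. Fix $t>0$ with $\mathsf p(t)-\mathsf p(0)\le t(m^++\varepsilon/4)$, and apply the display to $X\vee X^+$. This bounds the first expectation by $\varepsilon/4+t^{-1}\bar e_v(X)+o(1)$. The second is symmetric. ∎

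### 4.2 Calibrations

Let $c=(2q+1)\|\phi\|_\infty$. A *splitting* is a family $\kappa=(\kappa_b)_{b\in B}$ of measurable functions $\kappa_b(U,a)\in[-c,c]$, $a\in\Upsilon$, such that almost surely
$$\sum_b\kappa_b(U,\eta_b)\le\phi(\eta)\qquad\text{for all }\eta\in\Upsilon^B .$$
The splittings form a convex weak\* compact set.

Equality can be achieved along any chain in $\Upsilon^B$ by the greedy construction [E]. Extend the chain to a maximal one, $-=\eta^0<\eta^1<\cdots$, and put $\kappa_b(0)=\phi(-)/|B|$. If step $k$ raises coordinate $b$ to $a$, put $\kappa_b(a)-\kappa_b(a-1)=\phi(\eta^k)-\phi(\eta^{k-1})$. The required inequality follows by telescoping $\phi(\eta\wedge\eta^k)$ and using attractiveness.

For a splitting $\kappa$ put
$$j_{v,b}(X)=\mathbb E\,\kappa_b(\theta_vU,X_{v+b}),\qquad\pi_b=j_{0,b}(X^+)-j_{0,b}(X^-),\qquad p(\kappa)=\sum_b\pi_b\,b\in\mathbb R^d .$$

**Definition 4.4.** A splitting is a *calibration* if, for every rule $Y$ at $0$,
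$$\sum_b\mathbb E\,\kappa_b(U,Y\circ\theta_b)-S_0(Y)\ge-\mathsf p(0).$$
The *Wulff shape* is the compact convex set $\mathcal W=\{p(\kappa):\kappa\text{ a calibration}\}$. The *surface tension* is $\tau(\nu)=\max_{p\in\mathcal W}p\cdot\nu$.

For a calibration and any adapted $X$,
$$e_v(X)=s_v(X)+\sum_b\big(j_{v,b}(X)-j_{v-b,b}(X)\big),\qquad s_v(X)\ge0.\tag{4.1}$$
Indeed, $s_v$ is the sum of $\mathbb E\phi(X_{v+B})-\sum_bj_{v,b}$ and $\sum_bj_{v-b,b}-S_v(X_v)+\mathsf p(0)$, and both are nonnegative. For a droplet, $\sum_vs_v=\mathcal E(X)$.

We now show that $\tau$ is the free energy of a flat interface. For a unit vector $\nu$, let $\Sigma$ be the set of lattice points in a centred cylinder with $|x\cdot\nu|\le h$ whose base is a $(d-1)$-cube of side $\ell$. For adapted $\eta,\zeta$, let $\Gamma(\eta,\zeta)$ be the infimum of $\sum_{v\in\Sigma+B}e_v(X)$ over the adapted $X$ that, off $\Sigma$, equal $\eta$ on $\{v\cdot\nu\le0\}$ and $\zeta$ on $\{v\cdot\nu>0\}$.

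**Lemma 4.5.** *Calibrations exist, and $\ell^{1-d}\,\Gamma(X^-,X^+)\to\tau(\nu)$ as $h\to\infty$ and $\ell/h\to\infty$.*

**Proof.** Write $\Gamma=\Gamma(X^-,X^+)$, and call the competing fields admissible. By Lemma 4.2, $\Gamma\ge-C\ell^{d-1}$. For a family $\mathbf k=(\kappa^v)_{v\in\Sigma+B}$ of splittings put
$$\mathcal L(\mathbf k,X)=\sum_{v\in\Sigma+B}\Big(\sum_b\mathbb E\,\kappa^v_b(\theta_vU,X_{v+b})-S_v(X_v)+\mathsf p(0)\Big).$$
Given admissible $X^1,\dots,X^N$, sort them site by site into admissible fields $\tilde X^1\le\dots\le\tilde X^N$. Sorting is a succession of $\wedge,\vee$ operations. By Lemma 4.1(a) it does not increase $\sum_i\mathcal L(\mathbf k,X^i)$.

For each $v$ and $U$, choose $\kappa^v$ with equality along the chain $(\tilde X^i_{v+B})_i$. Then $N^{-1}\sum_i\mathcal L(\mathbf k,X^i)\ge\Gamma$. Since $\mathcal L$ is affine and weak\* continuous in $\mathbf k$, the minimax theorem gives a single $\mathbf k$ with
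$$\mathcal L(\mathbf k,X)\ge\Gamma\qquad\text{for all admissible }X.\tag{4.2}$$
Let $\hat\kappa=|\Sigma|^{-1}\sum_{v\in\Sigma}\kappa^v$. Test (4.2) with $X_v=Y\circ\theta_v$ on $\Sigma$. This shows that $\hat\kappa$ satisfies the calibration inequality up to $O(1/h)$. So every weak\* limit of the $\hat\kappa$ is a calibration.

Next, for $|t|\le h$, test (4.2) with the field that equals $X^-$ on $\Sigma\cap\{v\cdot\nu\le t\}$ and $X^+$ on the rest of $\Sigma$. Each summand of $\mathcal L$ is nonpositive at $X^+$ and at $X^-$. Comparing the summand at $v$ with its value for the phase present at $v$, we obtain
$$\Gamma\le\sum_{v\in\Sigma+B}\sum_b\big(1_{(v+b)\cdot\nu>t}-1_{v\cdot\nu>t}\big)\,\pi_b(\kappa^v)+O(h\ell^{d-2}).$$
Integration over $t\in[-h,h]$ gives
$$2h\,\Gamma\le|\Sigma|\,p(\hat\kappa)\cdot\nu+O(\ell^{d-1}+h^2\ell^{d-2}).$$
Hence $\limsup\ell^{1-d}\Gamma\le\tau(\nu)$.

Conversely, take any calibration and sum (4.1) over $\Sigma+B$. The sum of the $j$-terms does not depend on $X_\Sigma$, so it can be evaluated at the sharp interface. This gives
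$$\Gamma\ge\sum_{v\in\Sigma+B}\sum_b\big(1_{(v+b)\cdot\nu>0}-1_{v\cdot\nu>0}\big)\pi_b=\ell^{d-1}\,p(\kappa)\cdot\nu+O(\ell^{d-2}).\qquad∎$$

The next statement links $\tau$ to the usual definition. Let $Z^{\eta\zeta}$ be the partition function in $\Sigma$ with the constant boundary conditions $\eta$ below and $\zeta$ above the plane $\nu^\perp$.

**Proposition 4.6.** *In the same limit,*
$$\frac1{\ell^{d-1}}\log\frac{Z^{++}Z^{--}}{Z^{-+}Z^{+-}}\longrightarrow\tau(\nu)+\tau(-\nu).$$

**Proof.** By Lemma 4.1(b), the logarithm equals $\Gamma(-,+)+\Gamma(+,-)-\Gamma(+,+)-\Gamma(-,-)$. The function $\Gamma$ is submodular, and $\Gamma(X^\pm,X^\pm)=0$ by Lemma 4.2. Therefore
$$\Gamma(-,+)\ge\Gamma(-,X^+)+\Gamma(X^+,+)\ge\Gamma(X^-,X^+)+\Gamma(-,X^-)+\Gamma(X^+,+),$$
$$\Gamma(+,+)\le\Gamma(+,X^+)+\Gamma(X^+,+).$$
Combining these with their counterparts for $\Gamma(+,-)$ and $\Gamma(-,-)$ gives the lower bound.

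For the upper bound, let $\Sigma'$ be the cylinder of half the height. Use $X^{\Sigma,-}$ below $\Sigma'$, $X^{\Sigma,+}$ above it, and a nearly optimal interface inside it. Do the same with the phases exchanged. Near the top and bottom of $\Sigma'$, the fields $X^{\Sigma,\pm}$ and $X^\pm$ differ at $o(\ell^{d-1})$ sites in expectation, so the pasting costs $o(\ell^{d-1})$. For the same reason Lemma 4.2 shows that the discarded sums $\sum_{\Sigma'}e_v(X^{\Sigma,\pm})$ are at least $-o(\ell^{d-1})$. Now apply Lemma 4.5 to $\Sigma'$. ∎

If $\phi$ is invariant under $\omega\mapsto q-\omega$, the substitution $U\mapsto1-U$ shows that $\tau$ is even. It is then the classical limit of $\ell^{1-d}\log(Z^{++}/Z^{-+})$.

Finally we express the flow $j$ in terms of the configuration alone. The local fraction of the minus phase, and its impurity, are
$$u_v(\omega)=\frac{m^+-\bar\omega_v}{m^+-m^-},\qquad\iota_v=|u_v(1-u_v)| .$$
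Write $\partial_bg(v)=g(v+b)-g(v)$.

**Lemma 4.7.** *Let $\kappa$ be a calibration and $\varepsilon>0$. For all large $K$, all adapted $X$ and all finitely supported $g$,*
$$\Big|\sum_vg(v)(\bar e_v-\bar s_v)-\sum_{v,b}\pi_b\,\partial_bg(v)\,\mathbb Eu_v(X)\Big|\le\sum_{v,b}|\partial_bg(v)|\,\big(\varepsilon+C\,\mathbb E\iota_v(X)+C_\varepsilon\bar s_v\big).$$
*The constant $C_\varepsilon$ does not depend on $K$.*

**Proof.** Average (4.1) over blocks and sum by parts. Since $\sum_v\partial_bg(v)=0$, it remains to show that
$$\big|\bar j_{v,b}(X)-j_{0,b}(X^+)+\pi_b\,\mathbb Eu_v\big|\le\varepsilon+C\,\mathbb E\iota_v+C_\varepsilon\bar s_v.\tag{4.3}$$
On the event $\{|u_v|\le|1-u_v|\}$ we have $|u_v|\le2\iota_v$, and we use the identity
$$\overline{|X-X^+|}_{\,v}=2\,\overline{(X-X^+)_+}_{\,v}+(m^+-m^-)u_v+(\bar X^+_v-m^+).$$
The block averages of $\kappa_b(\theta_wU,X_{w+b})$ and $\kappa_b(\theta_wU,X^+_{w+b})$ differ by at most $C$ times this quantity plus $C/K$.

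On the complementary event we compare with $X^-$ in the same way, using
$$j_{0,b}(X^+)-\pi_bu_v=j_{0,b}(X^-)+\pi_b(1-u_v).$$
By the ergodic theorem, the block averages formed from $X^\pm$ converge in $L^1$ to their means. Now (4.3) follows from Lemma 4.3, because $\bar e_v\le\bar s_v+C/K$ by (4.1). ∎

## 5. Large deviations

Let $D=[-1,1]^d$. We consider the empirical field and its spatially resolved version,
$$R_n=\frac1{|V_n|}\sum_{v\in V_n}\delta_{\theta_v\omega},\qquad\mathcal R_n=\frac1{|V_n|}\sum_{v\in V_n}\delta_{(v/n,\,\theta_v\omega)},$$
with the weak topology. A *profile* is a measurable function $u:D\to[0,1]$, extended by $0$. Put
$$P^u=|D|^{-1}dx\otimes\big(u(x)P^-+(1-u(x))P^+\big).$$
With a standard even mollifier $\rho_\delta$, define
$$\mathrm{Per}_\tau(u)=\sup_{\delta>0}\int\tau\big(-\nabla(\rho_\delta*u)\big)\,dx .$$
This is nonnegative and does not change when $\mathcal W$ is translated. For a set $E$ of finite perimeter, $\mathrm{Per}_\tau(1_E)=\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}$, where $\nu_E$ is the outer normal.

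Call $\tau$ *nondegenerate* if $\mathcal W$ has an interior point. Equivalently, the limit in Proposition 4.6 is positive for every $\nu$. Define
$$\mathcal J(u)=\begin{cases}\infty&\text{if $\tau$ is nondegenerate and $u$ is not a.e. an indicator,}\\ \mathrm{Per}_\tau(u)&\text{otherwise,}\end{cases}$$
$$I(\alpha)=\inf\Big\{\mathcal J(u):\int u=\alpha|D|\Big\}.$$

**Theorem 5.1.** *For every profile $u$,*
$$\inf_A\liminf_{n\to\infty}\frac{\log P^+[\mathcal R_n\in A]}{n^{d-1}}=\inf_A\limsup_{n\to\infty}\frac{\log P^+[\mathcal R_n\in A]}{n^{d-1}}=-\mathcal J(u),$$
*where $A$ runs through the neighbourhoods of $P^u$. For every $\alpha\in[0,1]$, the same holds for $R_n$ and the neighbourhoods of $P^\alpha$, with limit $-I(\alpha)$.*

**Remark 5.2.** In particular, for every open $A$,
$$\liminf_{n\to\infty}n^{1-d}\log P^+[R_n\in A]\ge-\inf\{I(\alpha):P^\alpha\in A\},$$
and $I$ cannot be lowered at any $\alpha$. This is the optimal form of the bounds of [FO] and [Br].

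If $P^\pm$ are the only ergodic Gibbs measures, then $R_n$ satisfies a full large deviation principle with speed $n^{d-1}$. Indeed, the state space is compact, and every measure other than the $P^\alpha$ has a neighbourhood of probability at most $e^{-cn^d}$ by [FOr] and the variational principle.

If $\tau$ is nondegenerate and a homothetic copy of $\mathcal W$ of volume $\alpha|D|$ fits into $D$, Wulff's inequality [M] gives $I(\alpha)=d\,|\mathcal W|^{1/d}(\alpha|D|)^{1-1/d}$.

The rest of this section proves the theorem.

### 5.1 Lower bound

Let $E$ be a polyhedron and $\varepsilon>0$. Fix $h$ and $\ell/h$ large. Along each face of $nE$, place separated lattice translates of the corresponding cylinder $\Sigma$, centred within distance $\sqrt d$ of the face. They can be chosen to cover all but a fraction $O(1/\ell)+o(1)$ of the face.

In each cylinder let $X$ be a translate of a near-minimizer for $\Gamma(X^-,X^+)$. Put $X=X^-$ on the rest of $nE$ and $X=X^+$ elsewhere. The mismatch along the side of one cylinder costs $O(h\ell^{d-2})$. By Lemma 4.5, for large $n$,
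$$\mathcal E(X)\le(\mathrm{Per}_\tau(1_E)+\varepsilon)\,n^{d-1}.$$
By the ergodic theorem, $\mathcal R_n(X)$ converges in probability to $P^{1_{E\cap D}}$.

Let $A$ be a neighbourhood of this limit, defined by finitely many test functions that are local in $\omega$. Let $\mu$ be the law of $X$. Lemma 4.2 and the entropy inequality give
$$-\log P^+[\mathcal R_n\in A]\le\frac{\mathcal E(X)+\log2}{\mu[\mathcal R_n\in A]}\le(\mathrm{Per}_\tau(1_E)+2\varepsilon)\,n^{d-1}.$$
Sets of finite perimeter can be approximated in $L^1$ by polyhedra, with convergence of $\mathrm{Per}_\tau$ [M]. This proves the lower bound for their indicators, which settles the nondegenerate case.

In the degenerate case, translate $\mathcal W$ so that $0\in\mathcal W\subset\nu_0^\perp$ for a unit vector $\nu_0$. Then $\tau\ge0$, and $\tau$ is constant along $\nu_0$. After mollifying and shrinking, we may assume that $u$ is smooth with support inside $D$. Consider the laminates
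$$E_{k,t}=\big\{x:u(x)>\{k\,x\cdot\nu_0+t\}\big\},\qquad t\in[0,1].$$
As $k\to\infty$, their indicators converge weakly to $u$, uniformly in $t$. Their boundaries consist of pieces of hyperplanes normal to $\nu_0$, which cost nothing, and pieces of level sets of $u-k\,x\cdot\nu_0$. For large $k$ the coarea formula gives
$$\int_0^1\mathrm{Per}_\tau(1_{E_{k,t}})\,dt\le\int\tau(-\nabla u+k\nu_0)\,dx=\mathrm{Per}_\tau(u).$$
The lower bound for $u$ follows. ∎

### 5.2 Upper bound in terms of the perimeter

The event $\{\mathcal R_n\in A\}$ says nothing about the configuration far outside $V_n$, where other phases might appear. The next lemma shows that nothing can be gained there.

**Lemma 5.3.** *For $\varepsilon>0$ there is $k$ such that the following holds for large $n$. Let $\mu$ be a probability measure on $\Upsilon^{V_n}$ and $H=H_{V_n}(\mu|P^+)$. Then there are an adapted field $\tilde X$, with law $\mu$ on $V_n$, and a droplet $X$ such that*
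$$X=\tilde X\wedge X^+\text{ on }V_n,\qquad X=X^+\text{ off }V_{n+k},$$
$$\mathcal E(X)\le H+\varepsilon n^{d-1},\qquad\sum_{v\in V_n}e_v(\tilde X)\le H+Cn^{d-1}.$$

**Proof.** *Step 1.* Choose $N>n$ with $H_{V_n}(\mu|\gamma^+_{V_N})\le H+1$. Extend $\mu$ to $V_N$ by the conditional law of $\gamma^+_{V_N}$. Let $\tilde X$ be the quantile field of this extension, continued by $+$. By Lemma 4.1(b),
$$\sum_{v\in V_N+B}\big(f_v(\tilde X)-f_v(X'')\big)\le H+1$$
for every adapted $X''$ that equals $+$ off $V_N$. Take for $X''$ the field $\tilde X$ with its values on $V_n$ replaced by $X^+$. This gives the last assertion. Next take $X''=\tilde X\vee X^+$. By submodularity, the droplet $X'=\tilde X\wedge X^+$ satisfies $\mathcal E(X')\le H+1$.

*Step 2.* Let $e^-$ be the value of $e_v$ at the constant field $-$. For finite $\Lambda$ put
$$F(\Lambda)=\inf\{\mathcal E(Z):Z\text{ a droplet},\ Z=-\text{ on }\Lambda\}-e^-|\Lambda| .$$
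Then $F$ is translation invariant and submodular. Write $F(a_1,\dots,a_d)$ for its value on a box with these sides. Applying submodularity to a box and its unit translate shows that $F$ is concave in each $a_i$. Pasting in $-$ or $X^+$ on the box and using Lemma 4.2 gives
$$|F(a_1,\dots,a_d)|\le C\sum_i\prod_{j\ne i}a_j .$$

Let $w_i$ be the infimum of $F/\prod_{j\ne i}a_j$ over the boxes with $a_i=2r$. It is finite. Put $F_0=F$ and
$$F_i(a_{i+1},\dots,a_d)=\lim_{t\to\infty}t^{-1}F_{i-1}(t,a_{i+1},\dots,a_d).$$
These functions are concave in each variable, and $F_d=0$. With $a=2n+1$, concavity yields
$$F_{i-1}(a,\dots,a)\ge F_{i-1}(2r,a,\dots,a)+(a-2r)F_i(a,\dots,a)\ge w_ia^{d-i}+(a-2r)F_i(a,\dots,a).$$
Consequently
$$F(V_n)\ge a^{d-1}\sum_iw_i-O(n^{d-2}).\tag{5.1}$$

*Step 3.* Let $\varepsilon'>0$. For each $i$ choose a box and a droplet that realize $w_i$ up to $\varepsilon'$. Cover a plate of thickness $2r$ in direction $i$, with all other sides equal to $a$, by translates of that box. Let $Z^i$ be the minimum of the corresponding translates of the droplet.

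Since $\mathcal E$ is submodular and nonnegative, it is subadditive under $\wedge$. Hence
$$\mathcal E(Z^i)\le(w_i+\varepsilon'+2re^-)\,a^{d-1}+O(n^{d-2}).$$
Moreover $Z^i=-$ on the plate, and $Z^i=X^+$ beyond some distance $k$ from it, with $k$ independent of $n$.

Define $Y=-$ on $V_n$. On the two prisms over the faces of $V_n$ normal to direction $i$, let $Y$ be translates of the parts of $Z^i$ on the two sides of the plate. Put $Y=X^+$ elsewhere. No set $v+B$ reaches both sides of a plate. Apart from $O(n^{d-2})$ sites near edges, the terms $e_v(Y)$ are therefore those of the $Z^i$, together with the terms $e^-$ on $V_{n-r}$. By (5.1),
$$\mathcal E(Y)\le e^-|V_n|+F(V_n)+d\varepsilon'a^{d-1}+O(n^{d-2}).$$
Now put $X=X'\vee Y$. It equals $X'$ on $V_n$ and $X^+$ off $V_{n+k}$. Since $X'\wedge Y=-$ on $V_n$,
$$\mathcal E(X)\le\mathcal E(X')+\mathcal E(Y)-\mathcal E(X'\wedge Y)\le H+1+d\varepsilon'a^{d-1}+O(n^{d-2}).\qquad∎$$

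We can now prove that, for every profile $u$,
$$\inf_A\limsup_{n\to\infty}n^{1-d}\log P^+[\mathcal R_n\in A]\le-\mathrm{Per}_\tau(u).\tag{5.2}$$
Fix finitely many calibrations, with $p$-values $p_i$. Fix smooth compactly supported functions $g_i\ge0$ with $\sum_ig_i=1$ on $2D$, and put $\xi=\sum_ig_ip_i$. In the estimates below, constants may depend on these data.

Given $\varepsilon>0$, take $K$ so large that Lemma 4.7 applies to all these calibrations and $\int\iota_0\,dP^\pm<\varepsilon$. The function $u_0$ has mean $0$ under $P^+$ and mean $1$ under $P^-$. So there is a neighbourhood $A$ of $P^u$ such that the event $\{\mathcal R_n\in A\}$ lies in $\mathcal F_{V_{n+K}}$ and, for large $n$, implies
$$n^{-d}\sum_{v\in V_n}\iota_v\le C\varepsilon,\qquad n^{-d}\sum_{v\in V_n}u_v\operatorname{div}\xi(v/n)\ge\int u\operatorname{div}\xi-\varepsilon .$$

Apply Lemma 5.3 on $V_{n+K}$ to $\mu=P^+[\,\cdot\,|\,\mathcal R_n\in A]$, for which $H=-\log P^+[\mathcal R_n\in A]$. We need only consider those $n$ with $H=O(n^{d-1})$. By Lemma 4.3, applied to the single block $V_{n+K}$, the fields $X$ and $\tilde X$ differ there at $o(n^d)$ sites in expectation. For $v$ outside $V_{n+k+2K}$ we have $\mathbb Eu_v(X)=0$ and $\mathbb E\iota_v(X)<\varepsilon$.

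Now add the inequalities of Lemma 4.7 for the functions $g_i(\cdot/n)$. We have
$$\sum_i\sum_vg_i(v/n)\,\bar e_v=\mathcal E(X),\qquad\bar s_v\ge0,\qquad\sum_v\bar s_v=\mathcal E(X)=O(n^{d-1}).$$
The discrete gradients are $O(1/n)$. We obtain
$$H+\varepsilon n^{d-1}\ge\mathcal E(X)\ge n^{d-1}\Big(\int u\operatorname{div}\xi-C\varepsilon-o(1)\Big).$$
Thus the left side of (5.2) is at most $-\int u\operatorname{div}\xi$.

Finally, partition $\mathbb R^d$ into sets $O_i$ on which $p_i$ maximizes $-p_i\cdot\nabla(\rho_\delta*u)$. Take $g_i=\rho_\delta*1_{O_i}$, cut off outside $2D$. Then
$$\int u\operatorname{div}\xi=\int\max_i\big(-p_i\cdot\nabla(\rho_\delta*u)\big)\,dx .$$
Letting the $p_i$ become dense in $\mathcal W$ proves (5.2). ∎

### 5.3 Exclusion of mixtures

Assume now that $\tau$ is nondegenerate. Write $w(x)=u_{\lfloor nx\rfloor}(\omega)$ for the observed profile at block size $K$.

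**Lemma 5.4.** *For $M,\eta>0$ there is $\delta>0$ with the following property. For all large $K$, and all $n$ large depending on $K$, outside an event of $P^+$-probability at most $e^{-Mn^{d-1}}$,*
$$\int_Dw\,\frac{\partial G}{\partial x_i}\,dx\le\eta+C\int_D|w(1-w)|\,dx$$
*holds simultaneously for all $i$ and all $\frac12$-Lipschitz functions $G$ on $\mathbb R^d$ that vanish off $D$ and satisfy $|G|\le\delta$.*

**Proof.** *Step 1: one test function.* Fix $i$, and choose calibrations $\kappa,\kappa'$ such that $p(\kappa)-p(\kappa')$ is $\beta$ times the $i$th unit vector, with $\beta>0$. Let $\varepsilon>0$. For $g$ supported in $V_{3n/2}$ with $|g|\le1$, define the $\mathcal F_{V_{2n}}$-measurable function
$$\Psi_g=\sum_{v,b}\Big((\pi_b-\pi'_b)\,\partial_bg(v)\,u_v-2|\partial_bg(v)|\,(\varepsilon+C\iota_v)\Big),$$
with $C$ as in Lemma 4.7. Subtract the estimates of that lemma for $\kappa$ and $\kappa'$. The terms $\bar e_v$ cancel, and $\sum_vs_v=\sum_vs'_v=\mathcal E(X)$. So, with a new constant $C_\varepsilon$,
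$$\mathbb E\Psi_g(X)\le C_\varepsilon\,\mathcal E(X)\qquad\text{for every droplet }X.$$

On $V_{2n}$ the measures $P^+$ and $\gamma^+_{V_{2n}}$ agree up to a factor $e^{Cn^{d-1}}$. By Lemma 4.1(b), the quantile field of any $\mu$ on $\Upsilon^{V_{2n}}$, extended by $X^+$, therefore has energy at most $H_{V_{2n}}(\mu|P^+)+Cn^{d-1}$. Taking for $\mu$ the measure $P^+$ conditioned on the event below, we get
$$P^+\big[\Psi_g>C_\varepsilon(a+Cn^{d-1})\big]\le e^{-a}\qquad(a>0).\tag{5.3}$$

*Step 2: a small family of test functions.* Let $L$ be an integer, $\delta\le1$, $T=\delta n$ and $G_n(x)=nG(x/n)$. For $y\in[0,L)^d$, let $[v]$ be the point of $y+L\mathbb Z^d$ with $v\in[v]+[0,L)^d$. For $t\in[0,T)$ put
$$g(v)=\Big\lfloor\frac{[v]_d+G_n([v])-t}{T}\Big\rfloor-\Big\lfloor\frac{[v]_d-t}{T}\Big\rfloor .$$
Then $|g|\le1$, and $g$ vanishes off $V_{n+L}$.

We count the functions $g$ that arise as $G$, $y$ and $t$ vary. Each of the two integer parts is constant on the cubes of one of $L^d$ grids, and takes $O(1/\delta)$ values on $V_{2n}$. Since $G_n$ is $\frac12$-Lipschitz, each sublevel set is the region below a height function that changes by at most one cube between neighbouring columns. So for large $n$ there are at most $\exp\big(C\delta^{-1}(n/L)^{d-1}\big)$ such functions $g$.

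By (5.3), outside an event of probability $e^{-(M+1)n^{d-1}}$, all of them satisfy
$$\Psi_g\le C_\varepsilon\big(M+C+C\delta^{-1}L^{1-d}\big)\,n^{d-1}.\tag{5.4}$$

*Step 3: averaging.* Average (5.4) over uniform $t$ and $y$. The mean of $g(v)$ is $\hat G_n(v)/T$, where $\hat G_n(v)$ is the average of $G_n$ over $v-[0,L)^d$. The mean of $|\partial_bg(v)|$ is at most $C/T$, because the mean of $\big|[v+b]-[v]\big|$ is at most $C$.

Write $\partial_b\hat G_n(v)$ as an average of $b\cdot\nabla G_n$ over points within distance $L+r$ of $v$. Since $u_v$ changes by at most $C/K$ between neighbouring sites,
$$\sum_vu_v\,\partial_b\hat G_n(v)=n^d\Big(\int_Dw\;b\cdot\nabla G\,dx+O(L/K)\Big).$$
Multiplying the averaged inequality by $T/n^d$, we arrive at
$$\beta\int_Dw\,\frac{\partial G}{\partial x_i}\le C_\varepsilon\big((M+C)\delta+CL^{1-d}\big)+C\Big(\varepsilon+\frac LK+\int_D|w(1-w)|\Big)+o(1).$$
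Choose first $\varepsilon$, then $L$ and $\delta$, and then $K$ and $n$. ∎

We use the div–curl lemma of Murat and Tartar in the following form, a special case of the theorem in [CDM]. *Let $a_j\rightharpoonup a$ and $b_j\rightharpoonup b$ be weakly convergent vector fields in $L^2$ on a bounded Lipschitz domain, with $a_j\cdot b_j$ equi-integrable. Suppose that $\operatorname{div}a_j\to\operatorname{div}a$ and $\operatorname{curl}b_j\to\operatorname{curl}b$ in the norm of the dual of $W^{1,\infty}_0$. Then $a_j\cdot b_j\rightharpoonup a\cdot b$ in $L^1$.*

**Proof of Theorem 5.1.** For $\mathcal R_n$ it remains to show that, for nondegenerate $\tau$, a profile of finite rate is an indicator. So suppose that, for some $M$ and every neighbourhood $A$ of $P^u$,
$$\limsup_{n\to\infty}n^{1-d}\log P^+[\mathcal R_n\in A]>-M .$$
For each $j$, choose $K$ so large that $\int\iota_0\,dP^\pm<1/j$ and that Lemma 5.4 applies with $M+1$ and each of $\eta=1,\frac12,\dots,\frac1j$. Then choose $A$ small and a suitable large $n$. The event $\{\mathcal R_n\in A\}$ is more likely than the union of the $j$ exceptional events, so it contains a configuration outside all of them.

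In this way we obtain uniformly bounded observed profiles $w_j$ with the following properties:

1. $w_j\rightharpoonup u$ weakly in $L^2(D)$;
2. $\int_D|w_j(1-w_j)|\to0$;
3. $\int_Dw_j\nabla G_j\to0$ whenever the $G_j$ are uniformly Lipschitz, vanish off $D$, and tend to $0$ uniformly.

Let $(G_j)$ be any bounded sequence in $W_0^{1,\infty}(D)$. Along a subsequence it converges uniformly to some $G$. By property 1, $\int(w_j-u)\nabla G\to0$. By property 3, $\int w_j\nabla(G_j-G)\to0$. Also $\int u\,\nabla(G_j-G)\to0$, since the gradients converge weak\*. Hence $\nabla w_j\to\nabla u$ in the norm of the dual of $W^{1,\infty}_0(D)$.

The div–curl lemma, with $a_j=b_j=(w_j,0,\dots,0)$, now gives $w_j^2\rightharpoonup u^2$. By property 2, also $w_j^2\rightharpoonup u$. Thus $u=u^2$ almost everywhere. Together with Sections 5.1 and 5.2, this proves the statement for $\mathcal R_n$.

The field $R_n$ is the second marginal of $\mathcal R_n$, so the lower bound for $R_n$ is immediate. For the upper bound, consider the compact set of probability measures on $D\times\Omega$ with second marginal $P^\alpha$, and let $\Pi$ be one of them.

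If $\Pi$ is not of the form $|D|^{-1}dx\otimes Q_x$ with stationary $Q_x$, it has a neighbourhood that $\mathcal R_n$ cannot enter for large $n$. If it is of this form, almost every $Q_x$ is carried by the generic points of $P^-$ and $P^+$. Then $\Pi=P^u$ for a profile with $\int u=\alpha|D|$, and its rate is at least $I(\alpha)$.

Cover the compact set by finitely many of the resulting neighbourhoods. If $R_n$ is close enough to $P^\alpha$, then $\mathcal R_n$ lies in one of them. This gives the upper bound $-I(\alpha)$. ∎
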